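\documentclass[a4paper,12pt]{amsart}
\usepackage{amsfonts,amsmath,amssymb}

\title{Projective 3-folds with $\chi=1$ and Castelnuovo's criterion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\bQ}{{\mathbb Q}}
\newcommand{\bP}{{\mathbb P}}
\newcommand{\OO}{{\mathcal O}}
\newcommand{\rd}[1]{\lfloor{#1}\rfloor}
\newcommand{\ru}[1]{\lceil{#1}\rceil}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{setup}[thm]{}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}
\begin{abstract}
We prove that a nonsingular complex projective 3-fold with $\chi(\OO)=1$ is uniruled if and only if $P_8=P_{10}=P_{12}=0$. This gives a 3-dimensional form of Castelnuovo's criterion: a nonsingular projective 3-fold is rationally connected if and only if $q=h^0(S^2\Omega^2)=P_8=P_{10}=P_{12}=0$. In particular, a 3-fold with no covariant tensors of positive degree at most $36$ is rationally connected. Examples show that none of the three plurigenera can be omitted and that $36$ is optimal.
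\end{abstract}
\maketitle

\section{\bf Introduction}

In the classification of surfaces, finitely many numerical invariants decide the type. By Castelnuovo, a surface is rational if and only if $q=P_2=0$. By Enriques, it is ruled if and only if $P_{12}=0$. The purpose of this paper is to find the counterpart of Castelnuovo's criterion for complex projective 3-folds, where rational connectedness takes the place of rationality.

Let $V$ be a nonsingular projective 3-fold and set $P_m(V)=h^0(V,mK_V)$. By Miyaoka \cite{Mi88} and Mori \cite{Mori}, $V$ is uniruled if and only if all the $P_m(V)$ vanish. Koll\'ar, Miyaoka and Mori \cite{KMM} deduced that $V$ is rationally connected if and only if, in addition, $q(V)=h^0(V,S^2\Omega^2_V)=0$. This settles Mumford's conjecture in dimension 3, but it involves infinitely many conditions. These conditions force $\chi(\OO_V)=1$. Thus one needs to know how many plurigenera of a non-uniruled 3-fold with $\chi(\OO)=1$ can vanish.

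There are good answers at the two ends of the classification. If $V$ is of general type with $\chi(\OO_V)=1$, then $P_{12}\ge1$ by Fletcher \cite{Flt}, and $P_m\ge 1$ for all $m\ge14$ by M. Chen and L. Zhu \cite{CZ}. J. A. Chen and M. Chen \cite{CC} later removed the assumption on $\chi$ from Fletcher's theorem. The case $\kappa(V)=0$ was settled by Kawamata \cite{Ka86} and Morrison \cite{Mo}. For $\kappa(V)=1,2$ the known bounds come from the effective Iitaka fibration and are larger: see Fujino--Mori \cite{FM} for $\kappa=1$, and Ringler \cite{Ri}, whose theorem gives $P_{48}>0$, for $\kappa=2$.

Our main result makes no assumption on the Kodaira dimension.

\begin{thm}\label{main}
Let $V$ be a nonsingular projective 3-fold with $\chi(\OO_V)=1$. Then $V$ is uniruled if and only if
$$P_8(V)=P_{10}(V)=P_{12}(V)=0.$$
\end{thm}

It has the following consequence.

\begin{thm}\label{cast}
For a nonsingular projective 3-fold $V$, the following are equivalent:

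(i) $V$ is rationally connected;

(ii) $q(V)=h^0(V,S^2\Omega^2_V)=P_8(V)=P_{10}(V)=P_{12}(V)=0$;

(iii) $H^0(V,(\Omega^1_V)^{\otimes m})=0$ for $m=24,30,36$.
\end{thm}

In the last part we show that both theorems are sharp.

\begin{thm}\label{sharp}
For each $N\in\{5,8,12\}$ there is a non-uniruled nonsingular projective 3-fold $V_N$ with $\chi(\OO_{V_N})=1$ such that

(i) $P_m(V_N)\neq0$ if and only if $N\mid m$;

(ii) $H^0(V_N,(\Omega^1_{V_N})^{\otimes m})\ne0$ if and only if $3N\mid m$.
\end{thm}

So none of $P_8,P_{10},P_{12}$ can be omitted, and the numbers $12$ and $36$ cannot be lowered. A single plurigenus $P_m$ can replace the three exactly when $120\mid m$.

The new cases of Theorem \ref{main} are $\kappa=1$ and $\kappa=2$, where a minimal model has $K^3=0$. The numbers $8,10,12$ are the indices of three baskets which appear in the search of \cite[Section 3]{CZ} and are discarded there because they give $K^3=0$. In Section 2 we study such baskets by hand, using the unpacking method of \cite{CC}. Together with a vanishing theorem, this is enough for $\kappa=2$. For $\kappa=1$ the group $H^2(mK)$ intervenes. We deal with it in Section 3 by the canonical bundle formula and a fixed point argument.

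We work over $\mathbb C$. The symbols $\sim$, $\sim_{\bQ}$ and $\equiv$ denote linear, $\bQ$-linear and numerical equivalence. A minimal 3-fold is projective, has $\bQ$-factorial terminal singularities and has nef canonical divisor.

\section{\bf Baskets of minimal 3-folds with $K^3=0$}

\begin{setup}\label{RR}{\bf Riemann--Roch}.
Let $X$ be a projective 3-fold with terminal singularities. Reid \cite[\S10]{YPG} attaches to $X$ a basket $B$. It is a finite collection of pairs $(b,r)$ of coprime integers with $0<2b\le r$, and the least common multiple $I$ of the indices $r$ is the Cartier index of $K_X$. One has
\begin{equation}\label{c2}
\sum_B\Big(r-\frac1r\Big)=24\chi(\OO_X)+K_X\cdot c_2(X).
\end{equation}

For the rest of this section, assume that $X$ is minimal, $K_X^3=0$ and $\chi(\OO_X)=1$. By Miyaoka \cite{Mi87}, $K_X\cdot c_2(X)\ge0$. So
\begin{equation}\label{MR}
\sum_B\Big(r-\frac1r\Big)\ge24 .
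\end{equation}
The integers $\chi_m:=\chi(\OO_X(mK_X))$ are given, for $m\ge2$, by
\begin{equation}\label{chi}
\chi_m=1-2m+\sum_B\sum_{j=1}^{m-1}\phi_j(b,r),\qquad
\phi_j(b,r):=\frac{\overline{jb}\,(r-\overline{jb})}{2r},
\end{equation}
where the bar denotes the smallest non-negative residue modulo $r$.
\end{setup}

The following computation goes back to \cite{Ka86,Mo}. We include the proof because we do not assume $K_X\equiv0$.

\begin{lem}\label{flat}
If $K_X\cdot c_2(X)=0$, then $I$ divides $8$, $10$ or $12$, and $\chi_m=1$ for every positive multiple $m$ of $I$.
\end{lem}

\begin{proof}
Equality holds in \eqref{MR}. The sum of $\phi_j(b,r)$ over $r$ consecutive values of $j$ is $(r^2-1)/12$. So $\chi_m=1-2m+2m=1$ whenever $I\mid m$.

The sum $\sum_B1/r$ is an integer. Hence a prime power dividing one index divides a second one, and so is at most $12$. If there are indices divisible by $7$, $9$ or $11$, they form one of the collections $\{7,7\}$, $\{7,14\}$, $\{7,7,7\}$, $\{9,9\}$, $\{11,11\}$. In each case $\sum_B1/r$ is not an integer.

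In the same way, the indices divisible by $5$, if any, are $\{5,5,5,5,5\}$ or $\{5,5,10\}$. In the first case $I=5$. In the second, the other indices contribute $9/2$ to \eqref{MR}, so they are $\{2,2,2\}$ and $I=10$.

The indices divisible by $8$, if any, are $\{8,8\}$. The others then contribute $33/4$. Multiples of $3$ among them would have to be $\{3,3,3\}$, leaving the impossible contribution $1/4$. So $I=8$. In all remaining cases $I\mid12$.
\end{proof}

\begin{setup}\label{unpack}{\bf Unpacking}.
We use the basket denoted by $B^{(5)}$ in \cite{CC}, and derive the formulas we need. Set
$$S:=\sum_Bb,\qquad T:=\sum_B\frac{b^2}{r}.$$
With $u_+:=\max\{u,0\}$, one has
\begin{equation}\label{phi}
\phi_j(b,r)=\frac{jb}2-\frac{j^2b^2}{2r}+\sum_{k\ge1}(jb-kr)_+ .
\end{equation}
Any two consecutive members of the sequence
$$(1,2),\ (2,5),\ (1,3),\ (1,4),\ (1,5),\ (1,6),\ \dots$$
form a basis of $\mathbb Z^2$. A pair $(b,r)\in B$ which is not in this sequence will be called {\it packed}. It equals $i(b',r')+j(b'',r'')$ for two consecutive members and coprime integers $i,j>0$. Its {\it defect} is
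\begin{equation}\label{defect}
i\,\frac{b'^2}{r'}+j\,\frac{b''^2}{r''}-\frac{b^2}r=\frac{ij}{r'r''r}>0 .
\end{equation}
Let $\delta\ge0$ be the sum of the defects.

Replace each packed pair by its $i+j$ summands. In the resulting basket, let $x$, $y$ and $n_r$ $(r\ge3)$ be the multiplicities of $(1,2)$, $(2,5)$ and $(1,r)$. Set
$$\sigma:=\sum_{r\ge5}n_r,\quad U:=\sum_{r\ge5}\Big(\frac15-\frac1r\Big)n_r,\quad
\Lambda:=18x+24y+8n_3+3n_4 .$$
The definitions give
\begin{equation}\label{SL}
x+2y+n_3+n_4+\sigma=S,\qquad \Lambda=60(T+\delta+U)-12S .
\end{equation}
For $j\le5$, the last sum in \eqref{phi} is linear on the cone spanned by two consecutive members. So \eqref{chi} becomes
\begin{equation}\label{low}
\begin{aligned}
\chi_2&=\tfrac12(S-T)-3,\\
\chi_3&=\tfrac12(3S-5T)-5,\\
\chi_4&=3S-7T-7+x+y,\\
\chi_5&=5S-15T-9+3x+4y+n_3,\\
\chi_6&=\tfrac12(15S-55T)-11+7x+9y+3n_3+n_4 .
\end{aligned}
\end{equation}
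Combining \eqref{SL} and \eqref{low}, we get
\begin{equation}\label{key}
1+\chi_5+2\chi_6-5\chi_2-3\chi_3=\sigma+60U+60\delta\ \ge0 .
\end{equation}
\end{setup}

\begin{thm}\label{three}
Let $X$ be a minimal 3-fold with $K_X^3=0$ and $\chi(\OO_X)=1$. Assume $\chi_2=\chi_3=0$ and $\chi_4,\chi_5,\chi_6\le0$. Then $B$ is one of
\begin{align*}
B_8&=\{3\times(1,2),\ (1,4),\ 2\times(3,8)\},\\
B_{10}&=\{3\times(1,2),\ 2\times(2,5),\ (3,10)\},\\
B_{12}&=\{2\times(1,2),\ 2\times(1,3),\ (1,4),\ (5,12)\}.
\end{align*}
In particular $K_X\cdot c_2(X)=0$.
\end{thm}

\begin{proof}
We have $S=10$ and $T=4$. By \eqref{key}, $\chi_6=0$ and $60U\le1$. Each $(1,r)$ with $r\ge6$ contributes at least $2$ to $60U$. So $U=0$ and
$$\sigma-\chi_5+60\delta=1.$$
Solving \eqref{SL} and \eqref{low} gives
\begin{align*}
x&=3+\chi_4-2\chi_5+\sigma, & y&=2+2\chi_5-\sigma,\\
n_3&=2-3\chi_4-\chi_5+\sigma, & n_4&=1+2\chi_4-\chi_5-\sigma .
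\end{align*}

Suppose $\delta=0$. Then no pair is packed, and $(\chi_5,\sigma)$ is $(-1,0)$ or $(0,1)$. The left side of \eqref{MR} is $23+\chi_4$ or $\frac{118}5+\chi_4$ respectively, a contradiction.

Hence $\chi_5=\sigma=0$ and $\delta=\frac1{60}$. Since $n_4\ge0$, we get $\chi_4=0$ and $(x,y,n_3,n_4)=(3,2,2,1)$. The possible packed pairs and their defects are as follows:
$$\renewcommand{\arraystretch}{1.5}
\begin{array}{ccccc}
(3,7)&(4,9)&(5,11)&(5,12)&(7,16)\\
\frac1{70}&\frac1{45}&\frac3{110}&\frac1{60}&\frac3{80}\\ \hline
(3,8)&(4,11)&(5,13)&(2,7)&(3,10)\\
\frac1{120}&\frac2{165}&\frac2{195}&\frac1{84}&\frac1{60}
\end{array}$$
Every defect is at least $\frac1{120}$, with equality only for $(3,8)$. So the packed pairs of $B$ are two copies of $(3,8)$, or one $(3,10)$, or one $(5,12)$. This gives the three baskets. Each of them has $\sum(r-\frac1r)=24$.
\end{proof}

\begin{thm}\label{positive}
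Let $X$ be a minimal 3-fold with $K_X^3=0$ and $\chi(\OO_X)=1$. Then $\chi_m>0$ for some $m\in\{2,3,4,5,6,8,10,12\}$.
\end{thm}

\begin{proof}
Assume that all these $\chi_m$ are $\le0$. By Lemma \ref{flat}, the inequality \eqref{MR} is strict. Consider the integers
$$l:=\sum_B\phi_1=\frac{S-T}2,\qquad E:=\sum_B\phi_2=S-2T .$$
We have $l\le3$ since $\chi_2\le0$, and $l+E\le5$ since $\chi_3\le0$. Also $2l-E=T>0$.
\medskip

{\bf Step 1}. $E\ge2$.

Write $c=r-2b$, so that $\gcd(b,c)=1$ and $\phi_2=bc/(2b+c)$. This vanishes only for the pair $(1,2)$, and is otherwise at least $\frac13$. It never equals $1$, because $(b-1)(c-2)=2$ has no solution in coprime positive integers. Its values in $[\frac12,\frac23]$ are $\frac12,\frac35,\frac23$, taken at $(1,4),(1,5),(1,6)$. So if $E\le1$, the pairs of $B$ other than $(1,2)$ form one of
$$\emptyset,\quad \{3\times(1,3)\},\quad\{2\times(1,4)\},\quad\{(2,5),(1,5)\},\quad\{(1,3),(1,6)\}.$$
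The sum of $r-\frac1r-6\phi_1$ over $B$ is then $0,2,3,\frac{18}5,4$ respectively. Hence $\sum_B(r-\frac1r)\le6l+4\le22$, contradicting \eqref{MR}.
\medskip

It follows that $(l,E)$ is $(3,2)$, $(2,3)$ or $(2,2)$. In the first case $\chi_2=\chi_3=0$, and Theorem \ref{three} contradicts the strictness of \eqref{MR}. In the second case $(S,T)=(5,1)$, and \eqref{low} gives $\chi_4\ge1$. So we are left with $(S,T)=(6,2)$.
\medskip

{\bf Step 2}. $(x,y,n_3,n_4)$ is $(3,0,0,0)$, $(2,0,2,1)$ or $(0,2,1,0)$.

By \eqref{MR}, $\sum_Br\ge25>4S$. So $\sigma\ge1$. Set $R:=\sum_{r\ge5}(r-5)n_r$. Then
$$\sum_Br=30-(3x+5y+2n_3+n_4)+R,\qquad \Lambda=48+60(\delta+U).$$
Therefore
\begin{equation}\label{R}
R\ge3x+5y+2n_3+n_4-5\ge\frac\Lambda6-5\ge3+10U .
\end{equation}
Thus $R>0$, hence $U>0$, hence $R\ge4$. The function $k\mapsto\frac15-\frac1{5+k}$ is increasing and subadditive, so $U\ge\frac15-\frac19$ and $\Lambda\ge54$. Together with $\chi_6\le0$ and $\sigma\ge1$, this reads
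$$\left\{\begin{array}{l}
18x+24y+8n_3+3n_4\ge54,\\
7x+9y+3n_3+n_4\le21,\\
x+2y+n_3+n_4\le5.
\end{array}\right.$$
For $y=0$ the solutions are $(3,0,0,0)$ and $(2,0,2,1)$. For $y=1$ the last two inequalities give $\Lambda\le53$. For $y=2$ the only solution is $(0,2,1,0)$.
\medskip

{\bf Step 3}. None of the three solutions occurs.

For $(3,0,0,0)$ we have $\sigma=3$, $R\ge4$ and $60(\delta+U)=6$. The three indices $r\ge5$ must be $\{5,5,9\}$ or $\{5,5,10\}$. No packing is possible, so $\delta=0$ and $B=\{3\times(1,2),2\times(1,5),(1,10)\}$. This gives equality in \eqref{MR}, a contradiction.

For $(2,0,2,1)$ we have $\sigma=1$, $R\ge6$ by \eqref{R}, and $60(\delta+U)=7$. So $B$ contains $(1,11)$ or $(1,12)$. In the first case no other index is divisible by $11$, so $T$ is not an integer. In the second case $\delta=0$ and $B=\{2\times(1,2),2\times(1,3),(1,4),(1,12)\}$. This again gives equality in \eqref{MR}.

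For $(0,2,1,0)$ we have $\sigma=1$ and $R\ge7$. So $B$ consists of one pair $(1,r)$ with $r\ge12$, and of pairs with $\frac13\le\frac br\le\frac25$ whose sum is $(5,13)$. On this cone the last sum in \eqref{phi} is linear for $j\le7$. Its values at $(5,13)$ for $j=3,\dots,7$ are $2,7,12,21,31$. Hence
$$\chi_8=14S-70T-15+73=2,$$
a contradiction.
\end{proof}

\section{\bf Plurigenera of non-uniruled 3-folds with $\chi=1$}

\begin{setup}\label{van}{\bf Set up}.
Let $X$ be a minimal 3-fold with $\chi(\OO_X)=1$ and $\kappa(X)\in\{1,2\}$. By the abundance theorem \cite{Ka92}, $K_X^3=0$ and there is a fibration $f:X\to Z$ such that $K_X$ is $\bQ$-linearly equivalent to the pullback of an ample $\bQ$-divisor. By Koll\'ar \cite[Theorem 10.19]{Ko95}, for $m\ge2$ the sheaves $R^jf_*\OO_X(mK_X)$ are torsion free and have no higher cohomology. Hence
\begin{equation}\label{leray}
\chi_m=P_m-h^0(R^1f_*\OO_X(mK_X))+h^0(R^2f_*\OO_X(mK_X)).
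\end{equation}
\end{setup}

\begin{setup}\label{curve}{\bf The case $\kappa(X)=1$}.
Here $Z$ is a smooth curve, say of genus $g$. A general fiber $F$ is a minimal surface of Kodaira dimension $0$. Denote by $\beta\in\{1,2,3,4,6\}$ the order of $K_F$. We will use the following facts.
\medskip

(a) $K_X\cdot c_2(X)$ is a positive multiple of $c_2(F)$. So it vanishes exactly when $F$ is abelian or bielliptic.
\medskip

(b) The sheaves $R^jf_*\OO_X$ are locally free by \cite[Theorem 2.6]{Ko86}, since $X$ has rational singularities. Hence they commute with restriction to fibers.
\medskip

(c) Take a rational $\beta$-canonical form with neither zeros nor poles on the generic fiber. By Zariski's lemma its divisor is $f^*\Delta$ for a $\bQ$-divisor $\Delta$ on $Z$, and $\deg\Delta>0$. For every integer $j$ one has $f_*\OO_X(j\beta K_X)=\OO_Z(\rd{j\Delta})$. By duality,
$$R^2f_*\OO_X((j\beta+1)K_X)=\OO_Z(K_Z+\ru{j\Delta})\qquad(j\ge1).$$
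If $\beta\nmid m-1$, then $R^2f_*\OO_X(mK_X)=0$ by \ref{van}.
\medskip

(d) Assume $\beta=1$. Write $\Delta=\rd{\Delta}+\sum s_pp$ and $\deg\rd\Delta=2g-2+e$. Let $\mu_p$ be the denominator of $s_p$. As $f^*\Delta$ is integral, $\mu_p$ divides the multiplicity of each component of $f^*p$. So the log canonical threshold $c_p$ of $f^*p$ is at most $1/\mu_p$. The moduli part in the canonical bundle formula has non-negative degree \cite[Theorem 0.1]{Am}, that is, $\deg\Delta\ge2g-2+\sum(1-c_p)$. Therefore
\begin{equation}\label{cbf}
\sum_pt_p\le e,\qquad\text{where }\ t_p:=1-s_p-\frac1{\mu_p}\ge0 .
\end{equation}
\end{setup}

\begin{lem}\label{two}
In the situation of \ref{curve}, assume $\beta=1$, $g=0$ and $P_{12}(X)=0$. Then $\Delta$ has exactly two non-integral coefficients.
\end{lem}

\begin{proof}
We have $\deg\rd{12\Delta}<0$, so $e\le1$. Suppose $e=0$. Then $s_p=1-1/\mu_p$ for all $p$ by \eqref{cbf}, and $\sum s_p>2$. So the $s_p$ dominate one of
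$$(\tfrac12,\tfrac12,\tfrac12,\tfrac12),\quad(\tfrac23,\tfrac23,\tfrac23),\quad(\tfrac12,\tfrac34,\tfrac34),\quad(\tfrac12,\tfrac23,\tfrac56).$$
This gives $\deg\rd{12\Delta}\ge0$, a contradiction.

Thus $e=1$. Since $\sum s_p>1$, at least two of the $s_p$ are nonzero. Suppose that there are three, say $0<s_1\le s_2\le s_3$. Then $t_1+t_2+t_3\le1$. If $s_i=k/\mu_i<1/n$ for an integer $n\ge2$, then $\mu_i\ge nk+1$ and so
$$t_i\ge1-\frac{k+1}{nk+1}\ge\frac{n-1}{n+1}.$$

If $s_2\ge\frac12$, then $(s_2,s_3)$ dominates $(\frac12,\frac12)$. Otherwise $t_2\ge\frac13$, and there are three possibilities.
\begin{itemize}
\item If $s_3<\frac12$, then $t_1\le\frac13$ and so $s_1\ge\frac13$. The triple dominates $(\frac13,\frac13,\frac13)$.
\item If $s_3\ge\frac12$ and $s_2\ge\frac13$, then $t_1\le\frac23$ and so $s_1\ge\frac16$. The triple dominates $(\frac16,\frac13,\frac12)$.
\item If $s_3\ge\frac12$ and $s_2<\frac13$, then $t_1\le\frac12$ and so $s_1\ge\frac14$. The triple dominates $(\frac14,\frac14,\frac12)$.
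\end{itemize}
In every case $\sum\rd{12s_p}\ge12$, so $\deg\rd{12\Delta}\ge0$, a contradiction.
\end{proof}

The denominators $\mu_p$ of an abelian fibration can be arbitrarily large. The next lemma says that one of them is controlled by the singularities of $X$.

\begin{lem}\label{abelian}
In the situation of \ref{curve}, assume that $F$ is an abelian surface. Then there is a point $p\in Z$ such that $\mu_p>1$ and $\mu_p\mid I$.
\end{lem}

\begin{proof}
Consider the cup product
$$c:\ \wedge^2R^1f_*\OO_X\longrightarrow R^2f_*\OO_X .$$
It is a map of line bundles, and is an isomorphism at points with smooth fiber. The Leray spectral sequence gives
$$\chi(\OO_X)=\deg R^2f_*\OO_X-\deg R^1f_*\OO_X=\operatorname{length}(\operatorname{coker}c).$$
Since $\chi(\OO_X)=1$, the map $c$ vanishes at some point $p$. The fiber over $p$ is singular.

Choose a cyclic cover $\pi:Z'\to Z$, with group $G$, whose ramification index is $\mu_z$ over each point $z$ with singular fiber. Further branching at points with smooth fiber is allowed. Let $X'$ be the normalization of $X\times_ZZ'$, with the induced fibration $f':X'\to Z'$. Near the singular fibers, $X'\to X$ is \'etale in codimension one by \ref{curve}(d). Elsewhere $f'$ is smooth. So $X'$ is terminal. Moreover $K_{X'}$ is linearly equivalent to the pullback of an integral divisor on $Z'$. Hence $K_{X'}$ is Cartier and $K_{X'}\cdot c_2(X')=0$. By \eqref{c2}, $\chi(\OO_{X'})=0$. The computation above, applied to $f'$, shows that
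\begin{equation}\label{cup}
\wedge^2R^1f'_*\OO_{X'}\cong R^2f'_*\OO_{X'} .
\end{equation}

Let $p'$ lie over $p$, let $F'=f'^*p'$, and let $\gamma$ generate the stabilizer of $p'$. The order of $\gamma$ is $\mu_p$.
\medskip

\noindent{\bf Claim}. {\em $\gamma$ does not have the eigenvalue $1$ on $H^1(F',\OO_{F'})$.}
\medskip

Otherwise the completed stalk of $R^1f'_*\OO_{X'}$ at $p'$ has a basis $e_1,e_2$ with $e_1$ invariant and $e_2$ an eigenvector. Let $t$ be a local parameter at $p'$ which is an eigenvector, and let $k\ge0$ be minimal such that $t^ke_2$ is invariant. We have $R^jf_*\OO_X=(\pi_*R^jf'_*\OO_{X'})^G$. So the completed stalk of $R^1f_*\OO_X$ at $p$ has the basis $e_1,t^ke_2$. By \eqref{cup}, that of $R^2f_*\OO_X$ is generated by $t^ke_1\wedge e_2$. Then $c$ does not vanish at $p$. This proves the claim.
\medskip

In particular $\mu_p>1$. By \ref{curve}(b) and \eqref{cup},
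$$\sum_j(-1)^j\operatorname{tr}\big(\gamma\,|\,H^j(F',\OO_{F'})\big)=\det\big(1-\gamma\,|\,H^1(F',\OO_{F'})\big)\neq0 .$$
By the Lefschetz theorem for projective schemes \cite{BFQ}, this number vanishes if $\gamma$ has no fixed point. So $\gamma$ fixes a point of $F'$. Let $Q\in X$ be its image. The germ $(X,Q)$ has a connected cyclic cover of degree $\mu_p$ which is \'etale in codimension one. The local fundamental group of a terminal 3-fold point is cyclic of order equal to its index, because its index one cover is an isolated hypersurface singularity. Hence $\mu_p$ divides the index of $Q$, and so divides $I$.
\end{proof}

\begin{proof}[{\bf Proof of Theorem \ref{main}}]
All plurigenera of a uniruled variety vanish. Conversely, suppose that $V$ is not uniruled and that $P_8=P_{10}=P_{12}=0$. Then also $P_m=0$ for $1\le m\le6$. By \cite{Mori,Mi88}, $V$ has a minimal model $X$ with $\kappa(X)\ge0$. It has the same plurigenera, and $\chi(\OO_X)=1$. We derive a contradiction in each case.
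\medskip

{\bf Case 1}. $\kappa(X)=3$ or $0$.

If $\kappa(X)=3$, then $P_{12}\ge1$ by \cite{Flt}. If $\kappa(X)=0$, then $K_X\equiv0$. By \cite{Ka86,Mo}, a minimal 3-fold with $K_X\equiv0$ and $\chi(\OO_X)=1$ satisfies $NK_X\sim0$ for some $N\in\{2,3,4,5,6,8,10,12\}$. So $P_N=1$.
\medskip

{\bf Case 2}. $\kappa(X)=2$.

The sheaf $R^2f_*\OO_X(mK_X)$ is torsion free of rank $0$. So \eqref{leray} gives $P_m\ge\chi_m$ for all $m\ge2$. This contradicts Theorem \ref{positive}.
\medskip

In the remaining cases $\kappa(X)=1$, and we keep the notation of \ref{curve}.
\medskip

{\bf Case 3}. $F$ is bielliptic.

By Lemma \ref{flat} there is $m\in\{8,10,12\}$ with $\chi_m=\chi_{2m}=1$. If $\beta\nmid m-1$, then $P_m\ge1$ by \eqref{leray}. Since $\beta\in\{2,3,4,6\}$, the only other possibility is $(m,\beta)=(10,3)$. Then $H^0(F,20K_F)=H^2(F,20K_F)=0$, and $H^1(F,20K_F)=0$ because $\chi(\OO_F)=0$. All the sheaves $R^jf_*\OO_X(20K_X)$ vanish by \ref{van}. This contradicts $\chi_{20}=1$.
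\medskip

{\bf Case 4}. $F$ is an Enriques surface.

By \ref{curve}(b), $\chi(\OO_Z)=\chi(\OO_X)=1$, so $Z=\bP^1$. We have $\beta=2$, and $R^1f_*\OO_X(mK_X)=0$ for all $m\ge2$. Thus $\chi_m=P_m=0$ for $m=2,4,6$. For $j=1,2$ the sheaf $\OO_Z(\rd{j\Delta})$ has no cohomology, so $\deg\rd{j\Delta}=-1$.

Let $\nu_j$ be the number of non-integral coefficients of $j\Delta$. By \ref{curve}(c),
$$\chi_{2j+1}=h^0(K_Z+\ru{j\Delta})=\nu_j-2\qquad(j=1,2).$$
Hence $0\le\chi_5\le\chi_3$. Now \eqref{key} gives $3\chi_3\le1+\chi_5$, so $\chi_3=\chi_5=0$. Theorem \ref{three} gives $K_X\cdot c_2(X)=0$, contradicting \ref{curve}(a).
\medskip

{\bf Case 5}. $F$ is a K3 surface.

By duality $\deg R^2f_*\OO_X=-e$, so $1=\chi(\OO_X)=2-2g-e$. As $e\ge0$, we get $g=0$. By Lemma \ref{two}, $\Delta$ has two non-integral coefficients. For $1\le j\le5$ we have $P_j=0$, so
$$\deg\ru{j\Delta}\le\deg\rd{j\Delta}+2\le1\quad\text{and}\quad h^0(K_Z+\ru{j\Delta})=0 .$$
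Since $R^1f_*\OO_X(mK_X)=0$, formula \eqref{leray} gives $\chi_m=0$ for $2\le m\le6$. Again Theorem \ref{three} contradicts \ref{curve}(a).
\medskip

{\bf Case 6}. $F$ is an abelian surface.

By Lemmas \ref{flat} and \ref{abelian}, there are $p\in Z$ and $m\in\{8,10,12\}$ such that $ms_p$ is a positive integer. If $g\ge1$, then $\deg\rd{m\Delta}\ge m(2g-2)+1\ge g$, so $P_m>0$. If $g=0$, then $m\Delta$ has at most one non-integral coefficient by Lemma \ref{two}. Its degree is positive, so $\deg\rd{m\Delta}\ge0$ and again $P_m>0$.
\end{proof}

\begin{proof}[{\bf Proof of Theorem \ref{cast}}]
A rationally connected variety has no covariant tensors of positive degree \cite{KMM}. So (i) implies (iii).

The sheaves $S^2\Omega^2_V$ and $\OO_V(mK_V)$ embed in $(\Omega^1_V)^{\otimes4}$ and $(\Omega^1_V)^{\otimes3m}$. Tensor powers of a nonzero tensor are nonzero. So (iii) implies (ii).

Assume (ii). Then $h^{1,0}=h^{2,0}=h^{3,0}=0$, so $\chi(\OO_V)=1$. By Theorem \ref{main}, $V$ is uniruled. The rest is the argument of \cite{KMM}. A nonsingular model $W$ of the base of the maximal rationally connected fibration has dimension at most $2$ and is not uniruled. Tensors on $W$ pull back to tensors on $V$. So $q(W)=0$, and $W$ is not a curve. If $W$ were a surface, then $h^0(V,S^2\Omega^2_V)=0$ would give $P_2(W)=0$, and $W$ would be rational by Castelnuovo's criterion. Hence $W$ is a point, which is (i).
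\end{proof}

\section{\bf Examples}

The realization of prescribed indices by 3-folds with $K\equiv0$ goes back to Oguiso \cite{Og}. We need to control all covariant tensors, so we construct the examples directly.

\begin{lem}\label{quot}
Let $Y$ be a simply connected nonsingular projective 3-fold with a nowhere vanishing 3-form $\omega$. Let $\gamma$ be an automorphism of order $N>1$ which multiplies $\omega$ by a primitive $N$-th root of unity. Assume that $\langle\gamma\rangle$ acts freely outside a finite set and that $Y/\langle\gamma\rangle$ is terminal. Then a resolution $V_N$ of $Y/\langle\gamma\rangle$ has all the properties stated in Theorem \ref{sharp}.
\end{lem}

\begin{proof}
The quotient is terminal and its canonical class has order $N$. This gives (i), and shows that $V_N$ is not uniruled. It also gives nonzero tensors in every degree divisible by $3N$.

The holonomy group of $Y$ is $SU(3)$, and all holomorphic tensors on $Y$ are parallel \cite{Be}. By the invariant theory of $SL_3$, a nonzero covariant tensor has degree $3k$ and is a linear combination of permutations of $\omega^{\otimes k}$. It is $\gamma$-invariant only if $N\mid k$. Tensors on $V_N$ pull back to invariant tensors on $Y$, so (ii) follows. In particular $h^{i,0}(V_N)=0$ for $i>0$, and $\chi(\OO_{V_N})=1$.
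\end{proof}

\begin{proof}[{\bf Proof of Theorem \ref{sharp}}]
Let $\zeta$ be a primitive $N$-th root of unity. We construct pairs $(Y,\gamma)$ as in Lemma \ref{quot}.
\medskip

{\bf Case 1}. $N=5$.

Let $Y\subset\bP^4$ be the nonsingular quintic
$$x_0^4x_1+x_1^4x_2+x_2^4x_3+x_3^4x_4+x_4^4x_0=0,$$
and let $\gamma$ multiply $x_i$ by $\zeta^i$. It multiplies the equation by $\zeta$. The fixed points are the five coordinate points. At each of them the eigenvalues on the tangent space are $\zeta^2,\zeta^{-2},\zeta^4$. So the quotient is terminal, and $\gamma^*\omega=\zeta^4\omega$.
\medskip

{\bf Case 2}. $N=2n$ with $n=4$ or $6$.

Start from the rational elliptic surface over the $u$-line given by
$$y^2=x^3+ux+1\quad(n=4),\qquad y^2=x^3+x+u\quad(n=6).$$
Its fiber at $u=\infty$ is of type $III^*$ or $II^*$ respectively. The other singular fibers are $12/n$ nodal curves, over points $u_i$. Choose $a\in\mathbb C$ with $2a\ne u_i+u_j$ for all $i,j$, and make a logarithmic transform of multiplicity $n$ at $u=a$. The result is a Halphen surface, and is projective.

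Make the base change $t^n=1/(u-a)$, and let $h:W\to\bP^1$ be the relatively minimal model. Its fibers over $t=0,\infty$ are smooth, and its singular fibers are $12$ nodal curves. So $W$ is a rational elliptic surface with a section. The covering transformation $\tau$ over $t\mapsto\zeta^2t$ is an automorphism of $W$ of order $n$. On the fiber over $\infty$ it is a translation of order $n$. In the Weierstrass coordinates $t^2x,t^3y$ one sees that it acts on the fiber $E_0$ over $0$ as multiplication by $\zeta^{-2}$.

Set
$$Y:=\{(w,w')\in W\times W\mid h(w')=\zeta h(w)\},\qquad\gamma(w,w'):=(w',\tau w).$$
Since $\zeta^n=-1$, the choice of $a$ ensures that $t$ and $\zeta t$ are never both critical values of $h$. So $Y$ is one of Schoen's fiber products \cite{Sch}. It is nonsingular and simply connected, with $K_Y\sim0$.

The automorphism $\gamma$ covers $t\mapsto\zeta t$ and satisfies $\gamma^2=(\tau,\tau)$. So it has order $N$, and its nontrivial powers can have fixed points only over $0$ and $\infty$. As $n$ is even, every nontrivial subgroup of $\langle\gamma\rangle$ contains a nontrivial power of $\gamma^2$. So the action over $\infty$ is free. On $E_0\times E_0$ the map $\gamma$ is linear, with eigenvalues $\zeta^{-1}$ and $-\zeta^{-1}=\zeta^{n-1}$. Thus at a fixed point of $\gamma^k$ the eigenvalues on the tangent space of $Y$ are
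$$\zeta^k,\quad\zeta^{-k},\quad\zeta^{(n-1)k}.$$
Now $n-1$ is coprime to $N$. So the fixed points are isolated, the quotient is terminal, and $\gamma$ multiplies $\omega$ by the primitive root $\zeta^{n-1}$.
\end{proof}

\begin{rem}
The assumption on $\chi$ in Theorem \ref{main} cannot simply be dropped. Let a cyclic group of order $66$ act on a K3 surface, faithfully on its 2-form, and on an elliptic curve by translations. The quotient of the product has $\chi(\OO)=0$ and $q=1$, and its first nonzero plurigenus is $P_{66}$. We do not know whether Theorem \ref{main} holds for all 3-folds with $q=0$. Our method concerns nonvanishing only. It does not determine the optimal bound for birationality of pluricanonical maps of 3-folds of general type, the other problem studied in \cite{CZ}.
\end{rem}

\end{document}
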